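\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,booktabs}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\tO}{\tilde{O}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mx}{\mathsf{x}}
\newcommand{\ms}{\mathsf{s}}
\newcommand{\my}{\mathsf{y}}
\newcommand{\mz}{\mathsf{z}}
\newcommand{\cC}{\mathcal{C}}

\title{A Square-Root Lower Bound on the Number of Newton Systems\\ in Randomized Semidefinite Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider randomized algorithms that access a semidefinite program of order $n$ through Newton systems, with freely chosen right-hand sides and scaling matrices of condition number at most $\chi$. It is shown that every such algorithm needs $\sqrt n/\log^{O(1)}(n\chi)$ systems to halve the duality gap, even if it starts on the central path. The square root in the iteration bound of interior point methods is therefore optimal up to logarithmic factors.
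\end{abstract}

\section{Introduction}
Renegar \cite{Ren} showed that a linear program with $n$ inequalities can be solved to accuracy $\varepsilon$ with $O(\sqrt n\log(1/\varepsilon))$ Newton systems. Nesterov and Nemirovskii \cite{NN} extended this to every cone with a self-concordant barrier, replacing $n$ by the barrier parameter $\nu$. For the cone of positive semidefinite matrices of order $n$, one has $\nu=n$.

Much of the later work concerns the scaling matrix in the Newton system. Nesterov and Todd \cite{NT} found a canonical choice for symmetric cones. Tun\c{c}el \cite{Tun} and Myklebust and Tun\c{c}el \cite{MT} constructed scalings for general cones, which Dahl and Andersen \cite{DA} combined with a higher-order corrector in MOSEK. Badenbroek and Dahl \cite{BD} proved that a variant of this algorithm needs $O(\nu\log(1/\varepsilon))$ iterations. More recently, Dahl, Tun\c{c}el, and Vandenberghe \cite{DTV} and Zhang, Fu, and Dai \cite{ZFD} obtained $O(\sqrt\nu\log(1/\varepsilon))$ for related scalings. None of these bounds goes below the square root, although solvers take far fewer iterations in practice. It is natural to ask whether a better scaling, corrector, or neighborhood could do so.

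Several lower bounds are known for particular methods. Todd and Ye \cite{TY} showed that some long-step methods can need $\Omega(n^{1/3})$ iterations. Following Deza, Nematollahi, and Terlaky \cite{DNT}, Mut and Terlaky \cite{Mut} reached the exponent $1/2-o(1)$ for a predictor-corrector method. Allamigeon, Gaubert, and Vandame \cite{AGV} ruled out strong polynomiality for path following with any self-concordant barrier. These results do not apply to an algorithm that leaves the central path, or that uses random right-hand sides to learn about the data. The latter is known to help: it is how Lee and Sidford \cite{LS} compute the weights that replace $n$ by the rank of a linear program.

Lower bounds for all algorithms are available when the data are accessed through matrix-vector products. See Simchowitz, El Alaoui, and Recht \cite{SER} for eigenvectors, Braverman et al.\ \cite{BHSW} for linear systems, and Kornowski and Shamir \cite{KS} and Wu and Fang \cite{WF} for matrix games. A Newton system is a much stronger query, since its solution depends on the inverse of a matrix that the algorithm helps to design.

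In this paper, we prove a nearly tight lower bound for randomized algorithms that query Newton systems. The algorithm knows the cone, may use dense scaling matrices, and may compute without limit between queries. We construct a random semidefinite program on which it needs $\sqrt n/\log^{O(1)}(n\chi)$ queries to halve the initial gap, where $\chi$ bounds the condition number of its scalings.

The instance is a random subspace that contains a chain of about $\sqrt n$ hidden low-rank matrices. A good solution must use the whole chain, but one query uncovers only $O(\log^2n)$ links. Chains of random directions go back to Nemirovski \cite{Nem}, see also Woodworth and Srebro \cite{WS}. Hiding a planted direction in a random matrix and bounding a likelihood ratio is the approach of \cite{SER}. Two further ingredients are needed here: a description of what a Newton system reveals about a random subspace, and a resampling argument that treats a few links at a time.

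Section \ref{sec:pre} collects the tools we use. Section \ref{sec:problem} defines the queries, the instance, and the assumptions that should hold after every query. In Section \ref{sec:law}, we compute the law of the answers. Section \ref{sec:window} shows that past answers say little about the distant links, and Section \ref{sec:next} shows that the next answer cannot reach these links. The lower bound is derived in Section \ref{sec:analysis}.

\section{Preliminaries}\label{sec:pre}
The space $\Sn$ of symmetric matrices carries the trace inner product. We take $n$ divisible by four, so that its dimension is even: $N=n(n+1)/2=2d$. The Euclidean (Frobenius), operator, and nuclear norms are $\|\cdot\|$, $\|\cdot\|_\op$, and $\|\cdot\|_*$. The letters $c$ and $C$ denote positive absolute constants.

\subsection{Reduced Forms and Random Subspaces}
For a positive definite operator $Q$ and a subspace $X$, let $\det(Q|_X)$ be the determinant of the restricted quadratic form in an orthonormal basis. Given orthogonal subspaces $X$ and $S$, the \emph{reduced form} $Q'$ on $V=(X+S)^\perp$ is defined by $\langle v,Q'v\rangle=\min_{x\in X}\langle v+x,Q(v+x)\rangle$. It is a Schur complement of a compression. Hence, reduction preserves the L\"owner order and does not increase the rank of a perturbation. If $X\subseteq L\subseteq S^\perp$, then
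\begin{equation}\label{eq:det}
\det(Q|_L)=\det(Q|_X)\det(Q'|_{L\cap V}),\qquad \det Q'=\frac{\det Q\,\det(Q^{-1}|_S)}{\det(Q|_X)}.
\end{equation}

Let $L_0$ be a uniformly random $e$-dimensional subspace of $\mathbb R^M$, and let $\Gamma\succ0$. We write $\mu_\Gamma$ for the law of $\Gamma L_0$. Chikuse \cite{Chi} showed that
\begin{equation}\label{eq:macg}
\frac{d\mu_\Gamma}{d\mu_I}(L)=(\det\Gamma)^{-e}\det(\Gamma^{-2}|_L)^{-M/2}.
\end{equation}

\subsection{Concentration and Orthogonalization}
We use three standard inequalities, see e.g.\ \cite{Ver}. A $1$-Lipschitz function of a uniform unit vector in $\mathbb R^M$, or of a $\mathcal N(0,I/M)$ vector, deviates from its mean or median by more than $u$ with probability at most $2e^{-cMu^2}$. For $g\sim\mathcal N(0,\Sigma)$ with $\Sigma\preceq 2I$, the Hanson--Wright inequality states that
\begin{equation}\label{eq:hw}
\Prob\big(|g^\top Bg-\langle B,\Sigma\rangle|>u\big)\le2\exp\big(-c\min\{u^2/\|B\|^2,\ u/\|B\|_\op\}\big).
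\end{equation}
We also need the following consequence of eigenvalue rigidity. Let $\gamma\in\mathbb R^n$ list the $n$-quantiles of the semicircle law with variance $1/n$.

\begin{lemma}[{\cite[Theorem 2.2]{EYY}}]\label{lem:rigid}
Let $g\sim\mathcal N(0,I/N)$ in $\Sn$. For large $n$, with probability at least $1/2$, the ordered eigenvalues of $g$ are within Euclidean distance $n^{-9/10}$ of $\gamma$.
\end{lemma}

\begin{lemma}\label{lem:gs}
Suppose $m$ vectors have Gram matrix $I+E$, and let $|E|$ denote either $\sum_{ij}|E_{ij}|$ or $m\max_{ij}|E_{ij}|$. If $|E|\le1/10$, the matrix of the Gram--Schmidt process and its inverse are within $C|E|$ of $I$ in the same norm.
\end{lemma}
\begin{proof}
The Cholesky factor $I+M$ solves $M=\Theta(E-MM^\top)$, where $\Theta$ takes the lower triangle and halves the diagonal. Both norms are submultiplicative, so this equation defines a contraction of the ball $|M|\le2|E|$. The inverse is given by a Neumann series.
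\end{proof}

\section{Problem Statement}\label{sec:problem}

\subsection{Newton Systems}
Let $A:\Sn\to\mathbb R^d$ satisfy $AA^\top=I$, and put $b=AI_n$. We consider
\begin{equation}\label{eq:P}
\inf_x\{\langle I_n,x\rangle: Ax=b,\ x\succeq0\}.\tag{P}
\end{equation}
The pair $x=s=I_n$ is feasible, lies on the central path, and has duality gap $n$. As in \cite{BD}, the homogeneous model is described by the operator
\[
G(y,x,\tau,s,\kappa)=\big(Ax-\tau b,\ -A^\top y+\tau I_n-s,\ \langle b,y\rangle-\langle I_n,x\rangle-\kappa\big).
\]
An algorithm is a measurable, possibly randomized, rule that learns about $A$ through two kinds of queries.
\begin{enumerate}[label=(Q\arabic*)]
\item Choose $z$, and receive $G(z)$.
\item Choose a positive definite operator $W$ on $\Sn$ with condition number at most $\chi$, scalars $\tau\ge0$ and $\kappa>0$, and right-hand sides. Receive the solution $\Delta z$ to
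\[
G(\Delta z)=(r_1,r_2,r_3),\qquad W\Delta x+\Delta s=r_4,\qquad \tau\Delta\kappa+\kappa\Delta\tau=r_5.
\]
\end{enumerate}
The affine, centering, and corrector directions of \cite{DA,BD} have this form. The choice $\tau=r_5=0$ gives the Newton system without the homogeneous model.

\subsection{Subspace Queries}
Let $L=\ker A$. A \emph{subspace query} consists of an operator $W$ as above and a vector $r$. Its answer is the unique pair $(x,s)\in L\times L^\perp$ with $Wx+s=r$.

\begin{lemma}\label{lem:sim}
Suppose that $A$ is uniformly distributed given its kernel. Then each query (Q1) or (Q2) can be simulated with three subspace queries.
\end{lemma}
\begin{proof}
The restriction of $A$ to $L^\perp$ is a uniformly random isometry, which the simulator samples one direction at a time. To apply $A$, it projects onto $L^\perp$ and gives the new direction, if there is one, a random image. To apply $A^\top$ in a new direction, it needs a random vector in $L^\perp$, which it gets by projecting a Gaussian vector. A projection is a query with $W=I$, so this settles (Q1).

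For (Q2), write $\Delta x=x+\Delta\tau I_n+A^\top r_1$ and $\Delta s=s+\Delta\tau I_n-r_2$, where $x\in L$ and $s=-A^\top\Delta y\in L^\perp$. Then $Wx+s=r_4+r_2-WA^\top r_1-\Delta\tau(WI_n+I_n)$. Two more queries give $(x,s)$ as an affine function of $\Delta\tau$. The two scalar equations determine $\Delta\tau$ and $\Delta\kappa$, and $\Delta y=-As$.
\end{proof}

From now on, we fix a deterministic algorithm that makes subspace queries $(W_t,r_t)$. By rescaling, we may assume $I\preceq W_t\preceq\chi I$. The first $t$ answers form the \emph{transcript}. Let $X_t\subseteq L$ and $S_t\subseteq L^\perp$ be their spans, and let $V_t=(X_t+S_t)^\perp$.

Eliminating the components in $X_{t-1}$ and $S_{t-1}$ turns query $t$ into a query on $V_{t-1}$, with the reduced form of $W_t$ and a known right-hand side. If that right-hand side is zero, the answer is already known, so we assume it is not. For the laws considered below, $\dim X_t=\dim S_t=t$ almost surely.

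\subsection{The Instance}
Let $\Lambda=\log(n\chi)$ and $\delta=\Lambda^{-a_0}$, where $a_0$ is a sufficiently large absolute constant. We assume that $n$ is large and $\delta\ge n^{-1/100}$, and fix
\begin{gather*}
\beta=\delta\sqrt n,\qquad T=\lfloor\delta^2\sqrt n\rfloor,\qquad \sigma=n^{-1/4},\qquad \rho=\lceil\log_2n\rceil,\\
\Delta=3(\rho+2)^2,\qquad J_t=(t+1)\Delta,\qquad \ell=(T+2)\Delta.
\end{gather*}
We write $f\lesssim g$ or $f=\tO(g)$ if $|f|\le\Lambda^Cg$. The power in a conclusion may depend on the powers in the hypotheses, but never on $a_0$. Thus, $\tO(\delta)$ is small. We will often use that $\ell\lesssim T$, and that $\delta\beta=\sigma^2\beta^2=\delta^2/\sigma^2$ lies between $T$ and $2T$.

For $i=1,\dots,\ell$, \emph{site} $i$ consists of two unit vectors $v_i^+,v_i^-\in\mathbb R^n$. All these vectors are independent and uniform. With $P(v)=vv^\top-I_n/n$, let
\[
\bar u_i=\frac{P(v_i^+)+P(v_i^-)}{\sqrt2},\qquad \bar w_i=\frac{P(v_i^+)-P(v_i^-)}{\sqrt2}.
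\]
Applying Gram--Schmidt to $I_n,\bar w_1,\bar u_1,\dots,\bar w_\ell,\bar u_\ell$ gives the \emph{chain vectors} $u_0,w_1,u_1,\dots,w_\ell,u_\ell$. For $k\le\ell$, \emph{link} $k$ is the plane spanned by $u_{k-1}$ and $w_k$, with basis
\[
p_k=(u_{k-1}+w_k)/\sqrt2,\qquad q_k=(u_{k-1}-w_k)/\sqrt2.
\]
Link $\ell+1$ is the line through $p_{\ell+1}=u_\ell$, and we put $q_{\ell+1}=0$. Let $\Gamma$ multiply each $p_k$ by $1/\sigma$, multiply each $q_k$ by $\sigma$, and fix their orthogonal complement. Then
\begin{equation}\label{eq:gamma}
\Gamma^{-2}=I+\sum_k\big[(\sigma^2-1)p_kp_k^\top+(\sigma^{-2}-1)q_kq_k^\top\big],
\end{equation}
and the same formula with $p_k$ and $q_k$ exchanged gives $\Gamma^2$. The instance is $L=\Gamma L_0$, where $L_0$ is an independent uniform subspace of dimension $d$. Informally, $L$ nearly contains every $p_k$ and is nearly orthogonal to every $q_k$.

With probability at least $1-n^{-2}$, distinct site vectors satisfy
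\begin{equation}\label{eq:incoh}
\langle v,v'\rangle^2\le 20\log(n)/n.
\end{equation}
In that case, $\|\sum_vvv^\top\|_\op\le2$ by Gershgorin's theorem. Since $\langle P(v),P(v')\rangle=\langle v,v'\rangle^2-1/n$, Lemma \ref{lem:gs} then shows
\begin{equation}\label{eq:raw}
\|u_i-\bar u_i\|+\|w_i-\bar w_i\|\lesssim\sqrt T/n,\qquad \|u_i-\bar u_i\|_\op+\|w_i-\bar w_i\|_\op\lesssim1/n.
\end{equation}

\subsection{Hidden Links}
We measure how well the first $t$ answers correlate with a vector $a$ by
\[
|a|_X=\sqrt N\sup_{x\in X_t}\frac{\langle x,a\rangle}{\|\Gamma^{-1}x\|},\qquad |a|_S=\sqrt N\sup_{s\in S_t}\frac{\langle s,a\rangle}{\|\Gamma s\|}.
\]
A link is \emph{$\xi$-hidden} if $|a|_X,|a|_S\le\xi$ for all its unit vectors $a$. We will show that, with high probability, the following holds at every time $t\le T$.
\begin{enumerate}[label=(A\arabic*)]
\item All links $k>J_t-\rho-2$ are $\rho^2\beta$-hidden.
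\item All links $k>J_t$ are $\beta$-hidden.
\end{enumerate}
Both are trivial for $t=0$. Table \ref{tab} shows how the induction is organized.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Assumed & Derived & Result\\
\midrule
(A1) at time $t$ & (A2) at time $t$ & Theorem \ref{thm:window}\\
(A1) and (A2) at time $t-1$ & (A1) at time $t$ & Theorem \ref{thm:next}\\
\bottomrule
\end{tabular}
\caption{The two halves of the induction step}\label{tab}
\end{table}

\section{The Law of the Answers}\label{sec:law}
In this section, $\Gamma$ is any fixed positive definite operator and $L\sim\mu_\Gamma$. We start with the uniform case. Let $D_t(L)=\prod_{j\le t}\det(W_j|_L)$.

\begin{lemma}\label{lem:law}
Let $L\sim\mu_I$, condition on the first $t-1$ answers, and put $e=d-t+1$. Let $(x,s)$ be the projection of answer $t$ onto $V_{t-1}$, and let $W$ be the reduced form of $W_t$. Then $(x,L\cap V_t)$ has density proportional to
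\[
(\|x\|\|s\|)^{1-e}D_t(L).
\]
The reference measure is the $W$-surface measure on the ellipsoid $\langle x,s\rangle=0$, times the uniform law for $L\cap V_t$. In particular, given the transcript, $L\cap V_t$ has density proportional to $D_t$.
\end{lemma}
\begin{proof}
We use induction on $t$ and work in $V_{t-1}$, which has dimension $2e$. Suppose first that the subspace has law $\mu_{W^{-1/2}}$. This law is uniform for the inner product given by $W$, and $x$ is the projection of $W^{-1}r$ in that inner product. Hence, $\|x\|_W^2/\|W^{-1}r\|_W^2$ has the law $\mathrm{Beta}(e/2,e/2)$, and $x$ has density proportional to $(\|x\|_W\|s\|_{W^{-1}})^{1-e}$. Given $x$, invariance under the isometries that fix $x$ and $r$ shows that $L'=L\cap V_t$ is uniform for the reduced form $W'$. By \eqref{eq:macg}, its density is $(\det W')^{(e-1)/2}\det(W'|_{L'})^{1-e}$.

By induction and \eqref{eq:macg}, the actual law has density proportional to $D_{t-1}\det(W|_L)^e$ with respect to $\mu_{W^{-1/2}}$. Multiplying the three densities and using \eqref{eq:det} proves the claim.
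\end{proof}

\subsection{Likelihood of a Transcript}
Let $\pi_\Gamma$ be the density of the transcript under $\mu_\Gamma$ with respect to its law under $\mu_I$. The next lemma shows that $\pi_\Gamma$ is explicit up to a factor that varies slowly with $\Gamma$.

\begin{lemma}\label{lem:like}
We have $\pi_\Gamma=\det(\Gamma^{-2}|_{X_t})^{-d/2}\det(\Gamma^2|_{S_t})^{-d/2}h_\Gamma$, where
\[
|\log(h_\Gamma/h_{\Gamma'})|\le Ct\sum_i|\log\vartheta_i|,
\]
and the $\vartheta_i$ are the eigenvalues of $\Gamma'\Gamma^{-2}\Gamma'$.
\end{lemma}
\begin{proof}
Let $Q$ and $W_j'$ be the reductions of $\Gamma^{-2}$ and $W_j$ to $V_t$. Average \eqref{eq:macg} over the conditional law from Lemma \ref{lem:law}. Using \eqref{eq:det}, and \eqref{eq:macg} once more in $V_t$, we find the stated formula with
\[
h_\Gamma\propto(\det Q)^{t/2}\,\E_{L'\sim\mu_{Q^{-1/2}}}\prod_{j\le t}\frac{\det(W_j'|_{L'})}{\det(Q|_{L'})}\propto(\det Q)^{t/2}\,\E\prod_{j\le t}\det\big(B^\top Q^{-1/2}W_j'Q^{-1/2}B\big).
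\]
Here $B$ is a standard Gaussian matrix of size $(N-2t)\times(d-t)$. The last step uses that $B^\top B$ is independent of the range of $B$.

It suffices to change one $\vartheta_i$ at a time. Then $Q$ changes in one direction, by a factor between $1$ and $\vartheta_i$. In suitable coordinates, this multiplies one row $g$ of $B$ by a scalar $\lambda$. By the Cauchy--Binet formula, each determinant is a sum of squares of affine functions of $g$. Given the other rows, the product is therefore a sum of terms $f(\lambda g)^2$, where $f$ has degree at most $t$ and depends on $t$ orthonormal coordinates $\tilde g$ of $g$. For each term,
\[
\frac{d}{d\log\lambda}\E f(\lambda g)^2=\E\big[f(\lambda g)^2(\|\tilde g\|^2-t)\big].
\]
The Hermite recurrence gives $\E[f^2\|\tilde g\|^2]\le(2t+4\deg f)\E f^2$. The logarithmic derivative is thus at most $5t$ in absolute value.
\end{proof}

\begin{corollary}\label{cor:mismatch}
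For the instance of Section \ref{sec:problem}, with probability at least $1-n^{-2}$, we have for all $k$ and all $t\le T$,
\begin{equation}\label{eq:mismatch}
|q_k|_X\le2\sigma^2|q_k|_S+C\delta,\qquad |p_k|_S\le2\sigma^2|p_k|_X+C\delta.
\end{equation}
\end{corollary}
\begin{proof}
Fix the sites, and let $\Gamma'=\Gamma(I+(\sqrt2-1)q_kq_k^\top)$. Lemma \ref{lem:like} gives
\[
\log(\pi_{\Gamma'}/\pi_\Gamma)\ge\tfrac18\sigma^{-2}|q_k|_X^2-\tfrac14\sigma^2|q_k|_S^2-CT.
\]
By Markov's inequality, the left side exceeds $T$ with probability at most $e^{-T}$. Since $\sigma\sqrt T\le\delta$, the first bound follows. The second is symmetric.
\end{proof}

We denote by $\mathcal E$ the event that \eqref{eq:incoh} and \eqref{eq:mismatch} hold.

\subsection{The Random Part of an Answer}
The algorithm can steer the sum of the two halves of an answer. We now show that their difference, suitably normalized, is close to uniform. Let $\bar x$ be the component of $\Gamma^{-1}x_t$ orthogonal to $\Gamma^{-1}X_{t-1}$, and let $\bar s$ be the component of $\Gamma s_t$ orthogonal to $\Gamma S_{t-1}$. Round $\|\bar s\|/\|\bar x\|$ to the nearest power $\lambda$ of $1+n^{-2}$, and put
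\[
\omega_t=\frac{\lambda\bar x-\bar s}{\|\lambda\bar x-\bar s\|}.
\]

\begin{lemma}\label{lem:noise}
Suppose $\sigma I\preceq\Gamma\preceq I/\sigma$ and $\Gamma-I$ has rank at most $2\ell+1$. There is a fixed set $\mathcal L$ of $O(n^2\Lambda)$ values such that, given the first $t-1$ answers:
\begin{enumerate}[label=(\roman*)]
\item $\lambda\in\mathcal L$, except with probability $e^{-N}$.
\item For each $\lambda_0\in\mathcal L$, the law of $\omega_t$ restricted to the event $\lambda=\lambda_0$ is at most $e^{\tO(T)}$ times the uniform law on the unit sphere of $(\Gamma^{-1}X_{t-1}+\Gamma S_{t-1})^\perp$.
\item $|\tr[(\lambda I-W_t)(\lambda I+W_t)^{-1}]|\le N/1000$, except with probability $e^{-T}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Change coordinates so that $L$ is uniform. The scalings become $\Gamma W_j\Gamma$, whose eigenvalues are $e^{O(\Lambda)}$ from above and below. Use the notation of Lemma \ref{lem:law}. Any two pairs $(x,s)$ have normalizations that are related by a rotation of a four-dimensional subspace. Such a rotation changes $D_t$ by a factor $e^{O(T\Lambda)}$. Hence, $x$ has density proportional to $(\|x\|\|s\|)^{1-e}$, up to such a factor.

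(i): This density is within $e^{O(N\Lambda)}$ of the one under $\mu_{W^{-1/2}}$. Under that law, $\|x\|_W/\|s\|_{W^{-1}}$ lies outside $[\xi,1/\xi]$ with probability at most $(C\xi)^e$. Take $\xi=e^{-C\Lambda}$.

(ii): Put $Y=\lambda_0x-s$ and $Z=\lambda_0x+s$. The query becomes
\begin{equation}\label{eq:cayley}
Z=z+\cC Y,\qquad \cC=(\lambda_0I-W)(\lambda_0I+W)^{-1},\qquad z=2\lambda_0(\lambda_0I+W)^{-1}r.
\end{equation}
The possible answers form the ellipsoid $\phi(Y):=\|Y\|^2-\|z+\cC Y\|^2=0$, which meets every ray from the origin once. In the variable $\omega=Y/\|Y\|$, the reference measure is proportional to $\|Y\|^{2e}\langle\nabla\phi,Y\rangle^{-1}d\omega$. With $\xi=\langle Y,Z\rangle/\|Y\|^2$, we have $2\lambda_0\|x\|\|s\|=\|Y\|^2\sqrt{1-\xi^2}$. Up to a factor $e^{O(T\Lambda)}$, the density of $\omega$ is therefore proportional to
\[
(1-\xi^2)^{(1-e)/2}\cdot\frac{\|Y\|^2}{\|Y\|^2+\|z\|^2-\|\cC Y\|^2}.
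\]
Since $\|z\|\le2\|Y\|$, the second factor lies between $1/5$ and $(1-\|\cC\|_\op^2)^{-1}=e^{O(\Lambda)}$. The first factor is always at least $1$. When $\lambda=\lambda_0$, we have $|\xi|\le2n^{-2}$, so it is at most $2$. The claim follows because the density integrates to one.

(iii): We have $\xi=\langle\omega,z\rangle/\|Y\|+\langle\omega,\cC\omega\rangle$. By (ii) and concentration, this is within $10^{-4}$ of $\tr\cC/(2e)$, except with probability $e^{-cN}$. Hence, $|\tr\cC|\le2\cdot10^{-4}N$. By eigenvalue interlacing, replacing the reduced form of $\Gamma W_t\Gamma$ by $W_t$ changes this trace by $O(\ell)$.
\end{proof}

\section{Properties of a Window}\label{sec:window}
Fix a time $t\le T$ and a link $k>J_t$. The \emph{window} consists of the sites $i\le\ell$ with $k-1-\rho\le i\le k+\rho$, and its \emph{core} of those with $i\in\{k-1,k\}$. We call the list $(v_\alpha)$ of unit vectors in the window a \emph{configuration}. A quantity is \emph{outer} if it is a function of the transcript and the sites outside the window. We assume that those sites satisfy \eqref{eq:incoh}.

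The \emph{window links} are the links that involve a site of the window. They contain at most two chain vectors from other sites, which we call \emph{boundary vectors}. Our goal is to describe the law of the configuration given the outer data.

\subsection{Removing the Window}
Apply Gram--Schmidt as before, but skip the window. Call the resulting vectors $u_i^\circ,w_i^\circ$, and let $\Pi$ project onto their span. For $i$ in the window, put $u_i^\circ=(I-\Pi)\bar u_i$ and $w_i^\circ=(I-\Pi)\bar w_i$. Form $p_j^\circ$ and $q_j^\circ$ from these vectors. Define $\Gamma_\circ$ like $\Gamma$, using $p_j^\circ$ and $q_j^\circ$ and omitting the window links. Both $\Pi$ and $\Gamma_\circ$ are outer.

A configuration is \emph{separated} if $\sum_v\langle v_\alpha,v\rangle^2\lesssim T/n$ for each $\alpha$, where $v$ runs over all other site vectors.

\begin{lemma}\label{lem:remove}
Let the configuration be separated. The chain vectors before the window equal their counterparts $u_i^\circ,w_i^\circ$. The remaining chain vectors and their counterparts are related, in both directions, by a matrix $I+E$ with $\sum_{ij}|E_{ij}|\lesssim T/n$. Moreover, $|\log(h_\Gamma/h_{\Gamma_\circ})|\lesssim T$.
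\end{lemma}
\begin{proof}
The first claim is clear. By separation and Lemma \ref{lem:gs}, the coefficients of $\Pi\bar u_i$ and $\Pi\bar w_i$ in the outer basis have $\ell_1$-norm $\tO(T/n)$ for $i$ in the window. Project these $\bar w_i,\bar u_i$ off the earlier chain vectors, and append the later $w_j^\circ,u_j^\circ$. Gram--Schmidt applied to this list yields the remaining chain vectors. Its Gram matrix is within $\tO(T/n)$ of $I$ in the entrywise $\ell_1$-norm, so Lemma \ref{lem:gs} gives the second claim.

Now substitute into \eqref{eq:gamma}, and use $\Gamma_\circ q_j^\circ=\sigma q_j^\circ$ for the links outside the window. We see that $\Gamma_\circ\Gamma^{-2}\Gamma_\circ-I$ is the sum of a term of rank $O(\rho)$ and a term of nuclear norm $\tO(\sigma^{-2}T/n)=\tO(\delta^2)$. All eigenvalues $\vartheta_i$ of $\Gamma_\circ\Gamma^{-2}\Gamma_\circ$ lie in $[1/n,n]$. Hence, $\sum_i|\log\vartheta_i|\lesssim1$ by interlacing, and Lemma \ref{lem:like} applies.
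\end{proof}

Let the columns of $\hat X$ be obtained from $x_1,\dots,x_t$ by Gram--Schmidt in the norm $\|\Gamma_\circ^{-1}\cdot\|$. Obtain $\hat S$ from $s_1,\dots,s_t$ in the same way, using $\|\Gamma_\circ\cdot\|$. The $2t$ columns of
\[
\hat Y=(\Gamma_\circ^{-1}\hat X-\Gamma_\circ\hat S)/\sqrt2\qquad\text{and}\qquad \hat Z=(\Gamma_\circ^{-1}\hat X+\Gamma_\circ\hat S)/\sqrt2
\]
are orthonormal. Put $\mx(a)=\sqrt N\hat X^\top a\in\mathbb R^t$, and define $\ms,\my,\mz$ similarly. With the traceless matrices $Y_j=(I-\Pi)\hat Y_j$ and $Z_j=(I-\Pi)\hat Z_j$, let
\[
\eta(v)=\sqrt N\,(v^\top Y_jv)_{j\le t},\qquad \zeta(v)=\sqrt N\,(v^\top Z_jv)_{j\le t}.
\]
For $i$ in the window, $\my(u_i^\circ)$ and $\my(w_i^\circ)$ equal $(\eta(v_i^+)\pm\eta(v_i^-))/\sqrt2$. The same holds for $\mz$ and $\zeta$.

We call a separated configuration \emph{admissible} if, for all window links and all later links $j$,
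\begin{equation}\label{eq:adm}
\|\mx(p_j^\circ)\|+\|\ms(q_j^\circ)\|\lesssim\beta,\qquad \|\mx(q_j^\circ)\|+\|\ms(p_j^\circ)\|\lesssim\delta.
\end{equation}
For the later links, this is a condition on outer data. The vectors of a window link are fixed by $\Gamma_\circ$, so on them $\my=(\mx-\ms)/\sqrt2$ and $\mz=(\mx+\ms)/\sqrt2$. For these links, the second part of \eqref{eq:adm} is thus equivalent to
\begin{equation}\label{eq:link}
\my(u_{j-1}^\circ)=\mz(w_j^\circ)+\tO(\delta),\qquad \my(w_j^\circ)=\mz(u_{j-1}^\circ)+\tO(\delta).
\end{equation}
For $j=\ell+1$, it reads $\my(u_\ell^\circ)=\mz(u_\ell^\circ)+\tO(\delta)$.

\begin{lemma}\label{lem:energy}
On $\mathcal E$, assumption (A1) implies that the actual configuration is admissible. For every admissible configuration, $|a|_X=(1+o(1))\|\mx(a)\|$ and $|a|_S=(1+o(1))\|\ms(a)\|$ for all $a$, and
\begin{equation}\label{eq:energy}
\log\frac{\pi_\Gamma}{\pi_{\Gamma_\circ}}=E_0+\frac12\sum_\alpha\|\eta(v_\alpha)\|^2+\tO(T),
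\end{equation}
where $E_0\lesssim\beta^2$ is outer.
\end{lemma}
\begin{proof}
Let the configuration be admissible. By Lemma \ref{lem:remove}, replacing all $p_j^\circ,q_j^\circ$ by $p_j,q_j$ changes the values of $\mx$ and $\ms$ by $\tO(\beta T/n)=\tO(\delta^3)$ in total. Therefore, \eqref{eq:gamma} gives
\[
N(\hat X^\top\Gamma^{-2}\hat X-I)=-\sum_j\mx(p_j^\circ)\mx(p_j^\circ)^\top+E,\qquad \|E\|_*\lesssim\sigma^2\beta^2+\sigma^{-2}\delta^2+\beta\delta^3\lesssim T,
\]
where $j$ runs over the window links. The right side has nuclear norm $\tO(\beta^2)$, so the two norms on $X_t$ agree up to a factor $1+o(1)$. It also follows that
\[
-\frac d2\log\det(\hat X^\top\Gamma^{-2}\hat X)=\frac14\sum_j\|\mx(p_j^\circ)\|^2+\tO(T)=\frac12\sum_j\|\my(p_j^\circ)\|^2+\tO(T).
\]
The same holds for $\hat S^\top\Gamma^2\hat S$ with $q_j^\circ$. Lemmas \ref{lem:like} and \ref{lem:remove} now yield \eqref{eq:energy}, where $E_0$ is the contribution of the boundary vectors.

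Conversely, (A1) and \eqref{eq:mismatch} give the bounds \eqref{eq:adm} for $p_j,q_j$ in terms of $|\cdot|_X$ and $|\cdot|_S$. Separation follows from \eqref{eq:incoh}, so Lemma \ref{lem:remove} transfers these bounds to $p_j^\circ,q_j^\circ$. The computation above, with $\Gamma$ and $\Gamma_\circ$ exchanged, shows that the two norms again agree up to $1+o(1)$. This proves \eqref{eq:adm}.
\end{proof}

Let $\Prob_\circ$ be the law in which the transcript is generated with $\Gamma_\circ$. Under $\Prob_\circ$, the configuration is independent of the outer data. By \eqref{eq:energy}, every event $\mathcal D$ satisfies
\begin{equation}\label{eq:transfer}
\Prob(\mathcal D,\ \text{the configuration is admissible})\le e^{\tO(\beta^2)}\Prob_\circ(\mathcal D).
\end{equation}
This crude bound suffices for some purposes. It cannot give (A2), since a quadratic form in $v_\alpha$ may exceed its typical size by a factor $\beta$ with probability $e^{-O(\beta)}$. We therefore need to lower the loss to $e^{\tO(T)}$.

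\subsection{Gaussian Envelopes}
We call the outer data \emph{flat} if, for every unit $h\in\mathbb R^t$, we have $\|\Pi\hat Yh\|\lesssim\beta/n$ and the ordered eigenvalues of $\sum_jh_jY_j$ are within distance $\tO(\beta/n)$ of $\gamma$.

\begin{lemma}\label{lem:flat}
The probability that the configuration is admissible and the outer data are not flat is at most $e^{-\beta^2}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:noise} to $\Gamma_\circ$, and note that $\|\hat Y_j-\omega_j\|=O(n^{-2})$. Outside an event of probability $Te^{-N}$, the law $\Prob_\circ$ is at most $e^{\tO(T^2)}$ times a law in which each $\omega_j$ is conditionally uniform. In that law, we can obtain $\omega_j$ by projecting and normalizing independent vectors $g_j\sim\mathcal N(0,I/N)$. Each projection removes at most $2T$ dimensions.

Let $u=\Lambda^C\beta$. Chi-squared tail bounds give $\sum_j\|\omega_j-g_j\|^2\le u^2/N$, except with probability $e^{-cu^2}$. For a fixed unit $h$, the matrix $g=\sum_jh_jg_j$ is again $\mathcal N(0,I/N)$. By concentration and Lemma \ref{lem:rigid}, both $\|\Pi g\|$ and the distance from its eigenvalues to $\gamma$ are $O(u/n)$, with the same exceptional probability. Here we used that the ordered eigenvalues are $1$-Lipschitz. A net of $n^{O(T)}$ points extends this to all $h$. For large $C$, the claim follows from \eqref{eq:transfer}.
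\end{proof}

Assume that the outer data are flat. For $h\in\mathbb R^t$ with $\|h\|\lesssim\beta$, put
\[
H_h=\frac{2\sqrt N}{n}\sum_jh_jY_j,\qquad \varrho=\frac{2\|h\|^2}n,\qquad \Sigma_h=\big((1+\varrho)I_n-H_h\big)^{-1}.
\]
Flatness gives $\|H_h\|_\op\le C\|h\|/\sqrt n\lesssim\delta$. Differentiating the inverse shows
\begin{equation}\label{eq:sigma}
\|\Sigma_{h'}-\Sigma_h\|_\op\lesssim\frac{\|h'-h\|}{\sqrt n},\qquad \|\Sigma_{h'}-\Sigma_h-H_{h'-h}\|\lesssim\delta\|h'-h\|.
\end{equation}
Because the columns of $\hat Y$ and $\hat Z$ are orthonormal, flatness also gives
\begin{equation}\label{eq:orth}
\frac{\sqrt N}n\big(\langle Y_j,H_h\rangle\big)_j=h+\tO(\delta\|h\|),\qquad \big(\langle Z_j,H_h\rangle\big)_j=\tO(\delta\|h\|).
\end{equation}

Let $f_h$ be the density of $g/\|g\|$ for $g\sim\mathcal N(0,\Sigma_h)$, with respect to the uniform law. The weight in \eqref{eq:energy} is essentially the upper envelope of these densities.

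\begin{lemma}\label{lem:env}
If $\|h\|,\|\eta(v)\|\lesssim\beta$, then
\[
-\tfrac12\|\eta(v)-h\|^2-\tO(T)\le\log f_h(v)-\tfrac12\|\eta(v)\|^2\le\tO(T).
\]
\end{lemma}
\begin{proof}
The eigenvalues of $H_h$ are within $\ell_1$-distance $\tO(\beta^2/\sqrt n)=\tO(T)$ of the quantiles of the semicircle law with variance $\varrho$. The integral of $\log(1+\varrho-x)$ against this law is $\varrho/2$, as one sees by substituting $x=2\sqrt\varrho\cos\varphi$. Thus, $\frac12\log\det\Sigma_h^{-1}=\frac12\|h\|^2+\tO(T)$. With $\xi=\langle h,\eta(v)-h\rangle$, we have $v^\top\Sigma_h^{-1}v=1-2\xi/n$. By \eqref{eq:macg},
\[
\log f_h(v)=\tfrac12\|h\|^2-\tfrac n2\log(1-2\xi/n)+\tO(T).
\]
The middle term lies between $\xi$ and $\xi+2\xi^2/n\le\xi+\frac12\|\eta(v)-h\|^2$. It remains to note that $\frac12\|h\|^2+\xi+\frac12\|\eta(v)-h\|^2=\frac12\|\eta(v)\|^2$.
\end{proof}

\subsection{Resampling the Window}
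We would like to say that a core vector behaves like a sample from some $f_h$. It cannot be resampled alone, because \eqref{eq:link} ties it to its neighbors. Instead, we resample the core completely, its neighbors by one half, their neighbors by one quarter, and so on.

\begin{lemma}\label{lem:resample}
Fix flat outer data, a core vector $v_{\alpha_0}$, and a set $\mathcal B$ of unit vectors. The conditional probability that the configuration is admissible and $v_{\alpha_0}\in\mathcal B$ is at most
\[
e^{\tO(T)}\sup_{\|h\|\lesssim\beta}\ \int_{\mathcal B\cap\{\|\eta(v)-h\|\le1\}}f_h(v)\,dv.
\]
\end{lemma}
\begin{proof}
The conditional density of the configuration is proportional to $\pi_\Gamma/\pi_{\Gamma_\circ}$. We call the integral of this ratio over a set its \emph{weight}. Split the admissible configurations into $e^{\tO(T)}$ classes, such that within a class each pair $(\eta(v_\alpha),\zeta(v_\alpha))$ is within $n^{-3}$ of a fixed pair $(h_\alpha,\zeta_\alpha)$. Fix a class, and let $\mathcal A$ be its projection onto the vectors outside the core. Let $P$ be the probability of $\mathcal A$ under the product of the $f_{h_\alpha}$.

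By \eqref{eq:energy} and Lemma \ref{lem:env}, the part of the class where $v_{\alpha_0}\in\mathcal B$ has weight at most $e^{E_0+\tO(T)}P$ times the supremum in the statement. It thus suffices to show that the total weight is at least $e^{E_0-\tO(T)}P$.

\emph{Construction.} Put $\theta_\alpha=2^{-j}$ if the site of $v_\alpha$ is at distance $j$ from the core. Choose $\beta_1$ with $\beta\le\beta_1\lesssim\beta$ that bounds all $\|h_\alpha\|$ and $\|\zeta_\alpha\|$, and let
\[
\mathcal H=\{h':\|h_\alpha'-h_\alpha\|\le10\theta_\alpha\beta_1\text{ for all }\alpha\}.
\]
For $h'\in\mathcal H$, let $D_\alpha=\Sigma_{h'_\alpha}-(1-\theta_\alpha)\Sigma_{h_\alpha}$. By \eqref{eq:sigma} and $\Sigma_0=I_n$,
\begin{equation}\label{eq:D}
\|D_\alpha-\theta_\alpha I_n\|_\op\lesssim\theta_\alpha\delta,\qquad \|D_\alpha-\theta_\alpha I_n-H_{h'_\alpha-(1-\theta_\alpha)h_\alpha}\|\lesssim\theta_\alpha\delta\beta.
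\end{equation}
In particular, $D_\alpha\succ0$. Draw independent $g_\alpha\sim\mathcal N(0,\Sigma_{h_\alpha})$ and $\xi_\alpha\sim\mathcal N(0,I_n)$. For fixed $h'$, the vectors
\[
g_\alpha''=\sqrt{1-\theta_\alpha}\,g_\alpha+D_\alpha^{1/2}\xi_\alpha
\]
are independent, with laws $\mathcal N(0,\Sigma_{h'_\alpha})$. They do not depend on the $g_\alpha$ in the core.

Given its direction $v_\alpha$, the law of $\|g_\alpha\|^2$ is that of a chi-squared variable with $n$ degrees of freedom, divided by $v_\alpha^\top\Sigma_{h_\alpha}^{-1}v_\alpha$. Hence, with probability at least $P/2$, the $g_\alpha$ outside the core have directions in $\mathcal A$ and squared norms $n(1+O(\delta))$. We condition on such vectors.

Let $F\subset\mathbb R^n$ be spanned by these $g_\alpha$, their images under all $Y_j$ and $Z_j$, and the site vectors outside the window. Then $\dim F\lesssim T$. Let $G_\alpha$ be the projection of $D_\alpha^{1/2}\xi_\alpha$ onto $F^\perp$, and let $v_\alpha'$ be the direction of
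\[
g_\alpha'=\sqrt{1-\theta_\alpha}\,g_\alpha+G_\alpha.
\]
The choice of $F$ removes all cross terms from $\|g_\alpha'\|^2$, $g_\alpha'^\top Y_jg_\alpha'$, and $g_\alpha'^\top Z_jg'_\alpha$.

\emph{Estimates.} Fix an $n^{-10}$-net of $\mathcal H$ with $e^{\tO(T)}$ points. Projecting off $F$ changes $D_\alpha$ by $\tO(\theta_\alpha\sqrt T)$ in the Frobenius norm. By \eqref{eq:hw} and a union bound, with probability at least $1/2$ we have $\|\xi_\alpha\|\le2\sqrt n$ and, at every net point,
\begin{gather*}
|G_\alpha^\top BG_\alpha-\langle B,D_\alpha\rangle|\lesssim\theta_\alpha T,\qquad \|G_\alpha\|^2=\theta_\alpha n(1+\tO(\delta)),\\
|\langle G_\alpha,G_{\alpha'}\rangle|\lesssim\sqrt{nT}\quad(\alpha\ne\alpha'),\qquad \|m_\alpha\|^2\lesssim\theta_\alpha T.
\end{gather*}
Here $B$ ranges over the combinations of the $Y_j$ and $Z_j$ with unit coefficient vector, and $m_\alpha$ is the conditional mean of $D_\alpha^{1/2}\xi_\alpha-G_\alpha$ given $G_\alpha$. The first three estimates extend to all of $\mathcal H$, since $G_\alpha$ is $n$-Lipschitz in $h'$. Together with \eqref{eq:orth} and \eqref{eq:D}, they show that $(v_\alpha')$ is separated, and that
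\begin{equation}\label{eq:new}
\eta(v_\alpha')=h_\alpha'+\tO(\theta_\alpha\delta\beta),\qquad \zeta(v_\alpha')=(1-\theta_\alpha)\zeta_\alpha+\tO(\theta_\alpha\delta\beta).
\end{equation}

\emph{Choice of $h'$.} Consider the relations in \eqref{eq:link} whose left side belongs to a window site. Up to their error terms, they take the form $\eta=\mathcal R\zeta+\text{constant}$, where $\eta$ and $\zeta$ list the values at all $v_\alpha$. The linear map $\mathcal R$ satisfies $\|(\mathcal R\zeta)_\alpha\|\le2\max_{\alpha'}\|\zeta_{\alpha'}\|$, with $\alpha'$ in the same or an adjacent site. Define
\[
\Phi(h')=h'-(\eta(v')-h)+\mathcal R\big(\zeta(v')-(\zeta_\alpha)\big).
\]
This map is continuous. Adjacent values of $\theta_\alpha$ differ by at most a factor two, so \eqref{eq:new} gives $\|\Phi(h')_\alpha-h_\alpha\|\le10\theta_\alpha\beta_1$. By Brouwer's theorem, $\Phi$ has a fixed point in $\mathcal H$.

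At the fixed point, these relations hold as accurately as they do in the original class. The remaining relations have a boundary vector on the left. Their right sides change by $\tO(2^{-\rho}\beta)\le\delta$. Hence, $(v_\alpha')$ is admissible, with larger powers of $\Lambda$. This remains true at the nearest net point, and after moving each $g_\alpha'$ by $n^{-10}$.

\emph{Counting.} At a net point, given the $G_\alpha$, the vectors $g_\alpha''-g_\alpha'$ are Gaussian in $F$. They have mean $m_\alpha$ and covariance between $\frac12\theta_\alpha I$ and $2\theta_\alpha I$. All of them are therefore shorter than $n^{-10}$ with probability at least $e^{-\tO(T)}$. Summing over the net, we find a fixed $h'$ for which the directions of the $g_\alpha''$ are admissible with probability at least $e^{-\tO(T)}P$. These directions have density $\prod_\alpha f_{h'_\alpha}$. By Lemma \ref{lem:env} and \eqref{eq:energy}, the total weight is at least $e^{E_0-\tO(T)}P$.
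\end{proof}

We can now state what is known about a window.

\begin{theorem}\label{thm:window}
Let $B\in\Sn$ and a self-adjoint operator $\cC$ on $\Sn$ be outer, with $\|B\|\le2$ and $\|\cC\|_\op\le1$. The probability that $\mathcal E$ and (A1) hold while one of the following fails is at most $e^{-T}$.
\begin{enumerate}[label=(\roman*)]
\item Link $k$ is $\beta$-hidden.
\item If $k\le\ell$ and links $k$ and $k+1$ are $\beta$-hidden, then $|\langle B,u_k\rangle|+|\langle B,w_k\rangle|\le C\beta/n$.
\item All chain vectors $a,a'$ of window sites satisfy $|\langle a,\cC a'\rangle-\langle a,a'\rangle\tr\cC/N|\le C\sqrt\delta$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemmas \ref{lem:energy} and \ref{lem:flat}, we may assume admissibility and flatness. Let $g\sim\mathcal N(0,\Sigma_h)$, so that $\|g\|^2\ge n/2$ except with probability $e^{-cn}$.

(i): By \eqref{eq:sigma} and \eqref{eq:orth}, the mean of $(g^\top Z_jg)_j$ has norm $\tO(\delta\beta)$. By \eqref{eq:hw} and a net, $\|\zeta(g/\|g\|)\|>\beta/10$ has probability at most $e^{O(T)-c\beta}$. Lemma \ref{lem:resample} shows that all core vectors satisfy $\|\zeta(v_\alpha)\|\le\beta/10$, except with probability $e^{\tO(T)-c\beta}$. By \eqref{eq:link}, both $\my$ and $\mz$ are then at most $\beta/5+o(1)$ on the unit vectors of link $k$. Lemma \ref{lem:energy} gives the claim.

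(ii): The hypothesis implies $\|\eta(v_k^\pm)\|\le3\beta$. We include this condition in the set $\mathcal B$ of Lemma \ref{lem:resample}, so only $\|h\|\le4\beta$ matters. For the traceless part $B_0$ of $B$, the mean of $g^\top B_0g$ is then $O(\beta)$. By \eqref{eq:hw} and Lemma \ref{lem:resample}, $|\langle B,P(v_k^\pm)\rangle|\le C\beta/n$, except with probability $e^{\tO(T)-c\beta}$. Now use \eqref{eq:raw}.

(iii): Under $\Prob_\circ$, the mean of $\langle P(v_\alpha),\cC P(v_{\alpha'})\rangle$ is $\tr\cC/N+O(1/n)$ if $\alpha=\alpha'$, and zero otherwise. A deviation by $\sqrt\delta$ has probability at most $Ce^{-c\delta n}$. Since $\beta^2=\delta^2n$, the claim follows from \eqref{eq:transfer} and \eqref{eq:raw}.
\end{proof}

\section{Properties of the Next Answer}\label{sec:next}
With the right scaling matrix, a single Newton system would propagate along the entire chain. We show that the algorithm cannot find such a scaling.

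\begin{theorem}\label{thm:next}
Let $1\le t\le T$. The probability that $\mathcal E$ holds, (A1) and (A2) hold at time $t-1$, and (A1) fails at time $t$ is at most $n^{-3}$.
\end{theorem}
\begin{proof}
Put $\rho'=\rho+2$, and let $J$ be $J_{t-1}$ or $J_{t-1}+\rho\rho'$. Factor $\Gamma=\Gamma_\le\Gamma_>$ according to the links $k\le J$ and $k>J$, and let $U$ be the span of the latter. Take $\bar x,\bar s,\lambda$ as in Lemma \ref{lem:noise}, and rescale the answer so that $\|\bar s\|=1$. Define
\[
Y=\lambda\Gamma_>\bar x-\Gamma_>^{-1}\bar s,\qquad Z=\lambda\Gamma_>\bar x+\Gamma_>^{-1}\bar s.
\]
For $k>J$, let $m_k$ be the norm of the projection of $Z$ onto link $k$. This number does not depend on $J$. With $M_J=(3+\sum_{k>J}m_k^2)^{1/2}$, we have $\|Y\|=\|Z\|\le M_J\le3/\sigma$.

Write the query in the coordinates $(\Gamma_\le^{-1}x,\Gamma_\le s)$, and reduce it to $V=(\Gamma_\le^{-1}X_{t-1}+\Gamma_\le S_{t-1})^\perp$. As in \eqref{eq:cayley},
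\begin{equation}\label{eq:rel}
\Pi_VZ=z+\cC Y,\qquad \|z\|\le2M_J,
\end{equation}
where $\Pi_V$ projects onto $V$ and the contraction $\cC$ vanishes on $V^\perp$. For each $\lambda\in\mathcal L$, both $\cC$ and the direction of $z$ depend only on the earlier answers and the sites up to $J$. By Lemma \ref{lem:noise}(iii) and interlacing, $|\tr\cC|\le N/500$. Below, we apply Lemma \ref{lem:noise}, and Theorem \ref{thm:window} at time $t-1$, to all $\lambda\in\mathcal L$ and all chain vectors. This involves polynomially many exceptional events, each of probability at most $e^{-T}$.

Let $k>J+\rho'$, and let $a$ be a chain vector of link $k$. The window around the site of $a$ contains no site up to $J$. The vectors $Y$ and $\bar Y=\lambda\bar x-\bar s$ agree on $U^\perp$, so \eqref{eq:rel} gives
\begin{equation}\label{eq:four}
\langle Z,a\rangle=\langle Z,(I-\Pi_V)a\rangle+\langle z,a\rangle+\langle\bar Y,\Pi_{U^\perp}\cC a\rangle+\sum_{a'}\langle a,\cC a'\rangle\langle Y,a'\rangle,
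\end{equation}
where $a'$ runs over the chain vectors in $U$. We bound the four terms in turn.

By (A2) and \eqref{eq:mismatch}, a vector in $\Gamma^{-1}X_{t-1}$ has only a fraction $\tO(T^2/N)$ of its squared norm in $U$. Hence, $\|\Gamma_\le^{-1}x\|\ge\frac12\|\Gamma^{-1}x\|$ on $X_{t-1}$, and similarly on $S_{t-1}$. Thus, (A2) gives $\|(I-\Pi_V)a\|\le C\beta/n$, and the first term is at most $C\beta M_J/n$. The second term satisfies the same bound by Theorem \ref{thm:window}(ii).

The vector $\Pi_{U^\perp}\cC a$ is determined by $\lambda$, the sites, and the earlier answers. By Lemma \ref{lem:noise}(ii) and concentration, the third term is $\tO(\sqrt T/n)\le\beta/n$.

For the same reason, $\langle\bar Y,p_j\rangle$ and $\langle\bar Y,q_j\rangle$ are at most $\beta/n$. Therefore, $\langle Y,p_j\rangle$ and $\langle Z,p_j\rangle$ equal $(\sigma^{-1}\mp\sigma)\langle\lambda\bar x,p_j\rangle+O(\beta/n)$, and there is a similar formula for $q_j$. It follows that the projection of $Y$ onto link $j$ has norm at most $m_j+C\beta/n$. If $a'$ belongs to a site outside the window, Theorem \ref{thm:window}(ii) and \eqref{eq:raw} give $|\langle a,\cC a'\rangle|\le C\beta/n$. Here we take for $B$ the image under $\cC$ of the corresponding $\bar u_j$ or $\bar w_j$. By Theorem \ref{thm:window}(iii), the remaining coefficients $|\langle a,\cC a'\rangle|$ sum to at most $1/500+O(\rho\sqrt\delta)\le1/100$.

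Since $\ell\beta/n\lesssim\delta^3$, \eqref{eq:four} now yields, for all $k>J+\rho'$,
\[
m_k\le\tfrac14\max_{|j-k|\le\rho'}m_j+\epsilon,\qquad \epsilon=\frac{C\beta}n\Big(M_J+\sum_{j>J}m_j\Big).
\]
By induction, $m_k\le4^{-i}M_J+2\epsilon$ for $k>J+i\rho'$. Summing over $k$, and using $\ell\beta/n\lesssim\delta^3$ again, shows $\sum_{j>J}m_j\le C\rho M_J$. Taking $i=\rho$, we conclude that
\begin{equation}\label{eq:decay}
m_k\le C\rho\beta M_J/n\qquad\text{for all }k>J+\rho\rho'.
\end{equation}

Apply \eqref{eq:decay} to the first value of $J$. Since $\sqrt\ell\,\beta/(n\sigma)\lesssim\delta^2$, the second value of $J$ has $M_J\le2$. A second application gives $m_k\le C\rho\beta/n$ for $k>J_{t-1}+2\rho\rho'$. For a unit vector $a$ in such a link, the new answer increases $|a|_X^2$ by
\[
N\frac{\langle\Gamma\bar x,a\rangle^2}{\|\bar x\|^2}=N\frac{\langle Z+Y,a\rangle^2}{4\|\lambda\bar x\|^2}\le C\rho^2\beta^2,
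\]
and similarly for $|a|_S^2$. These links are thus $\rho^2\beta$-hidden. Because $J_t-\rho'\ge J_{t-1}+2\rho\rho'$, (A1) holds at time $t$.
\end{proof}

\section{Complexity Analysis}\label{sec:analysis}
We have seen that the end of the chain remains hidden for $T$ queries. It remains to show that a good solution would reveal it.

\subsection{Near-Optimal Solutions}
\begin{lemma}\label{lem:opt}
With probability at least $1-2n^{-2}$, the optimal value of \eqref{eq:P} is at most $n/5$, and every feasible $x$ with $\tr x\le3n/4$ satisfies $\langle x,u_\ell\rangle\ge\sqrt n/5$.
\end{lemma}
\begin{proof}
Assume \eqref{eq:incoh}. Then \eqref{eq:raw} gives
\begin{equation}\label{eq:psd}
u_i\pm w_i\succeq-\tO(1/n)I_n.
\end{equation}
Let $U$ be the span of the chain, let $R$ be the reflection in $L_0$, and put
\[
p=-u_0+(u_1-w_1)+\sum_{i=2}^\ell(u_i+w_i),\qquad q=-q_1+\sum_{k=2}^\ell q_k.
\]
The vector $p$ is a combination of the $p_k$, and both $p$ and $q$ have norm $\tO(\sqrt T)$. For a fixed unit vector $a$, we have $\langle a,Ra\rangle\lesssim1/n$ with high probability, and the rest of $Ra$ has a uniform direction. Hence, with probability at least $1-n^{-2}$, both $a=p$ and $a=q$ satisfy
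\begin{equation}\label{eq:leak}
\|\Pi_URa\|\lesssim T/n,\qquad \|\Pi_{U^\perp}Ra\|_\op\lesssim\sqrt{T/n}.
\end{equation}

The matrix $a=\sigma\Gamma(I+R)p=p+\sigma\Gamma Rp$ lies in $L$, and $\|a-p\|_\op\lesssim\delta/\sqrt n$ by \eqref{eq:leak}. Since $u_0=I_n/\sqrt n$, \eqref{eq:psd} shows that $I_n+0.9\sqrt n\,a$ is feasible. Its trace is $0.1n+\tO(\delta n)\le n/5$.

Next, let $x=I_n+a$ be feasible with $\tr x\le3n/4$. Then $\langle a,u_0\rangle\le-\sqrt n/4$ and $\|a\|_*\le2n$. By \eqref{eq:psd},
\[
\langle a,u_1+w_1\rangle\ge-\tO(1),\qquad \langle a,u_i-w_i\rangle\ge-\tO(1)\quad(2\le i\le\ell).
\]
The matrices on the left sum to $u_0+u_\ell+\sqrt2q$. Therefore,
\[
\langle x,u_\ell\rangle=\langle a,u_\ell\rangle\ge\sqrt n/4-\tO(T)-\sqrt2\langle a,q\rangle.
\]
Because $\Gamma^{-1}a\in L_0$, we have $\langle a,q\rangle=\sigma\langle\Gamma^{-1}a,q\rangle=\sigma\langle\Gamma^{-1}a,Rq\rangle$. By \eqref{eq:leak}, this is at most
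\[
\|a\|\,\|\Pi_URq\|+\sigma\|a\|_*\|\Pi_{U^\perp}Rq\|_\op\lesssim\delta\sqrt n.\qedhere
\]
\end{proof}

\subsection{Complexity Result}
\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $n$ divisible by four and all $\chi\ge1$. Suppose a randomized algorithm uses the queries (Q1) and (Q2), with scaling matrices of condition number at most $\chi$. Suppose that for every $A$, with probability at least $1/2$, it returns a feasible solution to \eqref{eq:P} whose objective value is within $n/2$ of the optimum. Then, in the worst case, it makes at least
\[
\left\lfloor\frac{\sqrt n}{\log^C(n\chi)}\right\rfloor
\]
queries.
\end{theorem}
\begin{proof}
Take $C$ much larger than $a_0$. If the bound is nonzero, then $n$ is large, $\delta\ge n^{-1/100}$, and the bound is at most $T/3$. Suppose the algorithm makes fewer queries. Draw $L$ as in Section \ref{sec:problem}, and draw $A$ uniformly given $L$. By Lemma \ref{lem:sim}, the algorithm can be simulated with $T$ subspace queries. Fixing its random choices, we obtain a deterministic algorithm that succeeds with probability at least $1/2$ over $L$.

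By Corollary \ref{cor:mismatch} and Theorems \ref{thm:window}(i) and \ref{thm:next}, with probability $1-O(n^{-2})$, the event $\mathcal E$ holds and (A1) and (A2) hold at time $T$. The output $x$ is a function of the transcript, and $\ell>J_T$. Theorem \ref{thm:window}(ii) therefore gives $|\langle x,u_\ell\rangle|\le O(\beta/n)\|x\|$, again with probability $1-O(n^{-2})$.

On the event of Lemma \ref{lem:opt}, a successful output has $\|x\|\le\tr x\le7n/10$. It would thus satisfy
\[
\sqrt n/5\le\langle x,u_\ell\rangle\le O(\beta)=O(\delta\sqrt n),
\]
which is false. Hence, the algorithm succeeds with probability $O(n^{-2})$, a contradiction.
\end{proof}

The short-step method \cite{NN} solves the same problem with $O(\sqrt n)$ queries. Its iterates stay near the part of the central path with $\mu\ge c$, where $\tr x+\tr s=O(n)$ and $x^{-1}=s/\mu$. Its scaling matrices therefore have condition number $O(n^4)$. This gives the following conclusion.

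\begin{corollary}
For large $n$ and $n^5\le\chi\le\exp(\log^{O(1)}n)$, the randomized query complexity of this problem lies between $\sqrt n/\log^{O(1)}n$ and $O(\sqrt n)$. If $\chi\le\exp(\nu^{o(1)})$, no randomized algorithm for conic optimization in this model halves the duality gap with $O(\nu^{1/2-c})$ Newton systems, for any fixed $c>0$.
\end{corollary}

\section{Concluding Remarks}
Theorem \ref{thm:main} shows that no choice of barrier, positive definite scaling, neighborhood, higher-order corrector, or randomization lowers the exponent $1/2$ for semidefinite optimization, as long as the scalings have condition number $\exp(n^{o(1)})$. The same then holds for methods that handle general nonsymmetric cones. A method with a better exponent must use more extreme scalings, or access the constraints in another way.

The theorem counts right-hand sides, not factorizations or arithmetic operations. It concerns a fixed reduction of the gap, so we have not shown that the factor $\log(1/\varepsilon)$ is necessary. Finally, the proof uses the large supply of rank-one matrices in which to hide the chain. We leave open whether randomized algorithms obey the same bound for linear programs, or for products of exponential and power cones.

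\end{document}
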